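\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\title{The Query Complexity of Estimating the Maximum\\ of a Submodular Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study how many value queries are needed to estimate the maximum of a
nonnegative submodular function on $n$ elements, when no set has to be
returned. Constantly many queries reach every ratio below $1/4$, double
greedy reaches every ratio below $1/2$ with $O(n)$ queries, and larger
ratios cost exponentially many. We determine the complexity in between.
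It has one further threshold, at $\sqrt2-1$.

For every fixed ratio strictly between $1/4$ and $\sqrt2-1$, the
randomized query complexity is $\Theta(\log\log n)$. The algorithm
estimates a random-chain lower bound by sampling marginals of elements
that it never identifies.

For every fixed ratio strictly between $\sqrt2-1$ and $1/2$, the
complexity is $\Theta(n)$, and nonadaptive algorithms need exponentially
many queries. The same proof shows that returning a set of ratio above
$1/4$ takes $\Omega(n)$ queries, which closes a logarithmic gap.
\end{abstract}

\section{Introduction}

Let $f$ be a nonnegative submodular function on $n$ elements, given by a
value oracle, and let $\OPT$ be its largest value. Approximating $\OPT$
generalizes the maximum cut problem in graphs and digraphs. Feige,
Mirrokni, and Vondr\'ak~\cite{FMV11} showed that a uniformly random set has
expected value at least $\OPT/4$, and that exceeding $1/2$ by a constant
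takes exponentially many queries. The double-greedy algorithm of
Buchbinder, Feldman, Naor, and Schwartz~\cite{BFNS15} attains $1/2$ with
$O(n)$ queries. If a set must be returned, there is little room between
these two algorithms: Li, Feldman, Kazemi, and Karbasi~\cite{LFKK22} proved
that every constant ratio above $1/4$ costs $\Omega(n/\log n)$ queries.

That lower bound says nothing about the number $\OPT$ itself, which may be
much easier to learn than a set achieving it. For monotone functions under a
cardinality constraint, Peng and Rubinstein~\cite{PR25} showed that
estimation can still require nearly linearly many queries. The question is
what happens without constraints. To our knowledge, no ratio above $1/4$
was known with $o(n)$ queries, and no ratio below $1/2$ was known to
require more than a constant number.

Our starting point is a recent paper of Hajiaghayi~\cite{Haj26} on dynamic
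maximization. It proves that the positive marginals along a random ordering
certify a $\sqrt2-1$ fraction of $\OPT$ in expectation. After a
preprocessing phase that examines every element, it tracks this certificate
under updates. It also shows that the constant is tight for this particular
certificate. We prove that the same ratio can be reached from scratch with
$O(\log\log n)$ queries, and that no algorithm with $o(n)$ queries does
better.

\subsection{Our results}

A \emph{$\rho$-estimator} is a randomized algorithm that, on every
nonnegative submodular function, reports a number in $[\rho\OPT,\OPT]$ with
probability at least $2/3$. Let $Q_\rho(n)$ be the least worst-case number
of queries of a $\rho$-estimator. We write $\alpha=\sqrt2-1$.

\begin{theorem}[Query complexity of estimation]\label{thm:main}
For every fixed $\rho\in(0,1]\setminus\{1/4,\alpha,1/2\}$, the order of
$Q_\rho(n)$ is as given in Table~\ref{tab}.
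\end{theorem}

\begin{table}[h]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Ratio & $Q_\rho(n)$ & Upper bound & Lower bound\\
\midrule
$0<\rho<1/4$ & $\Theta(1)$ & \cite{FMV11} & trivial\\
$1/4<\rho<\sqrt2-1$ & $\Theta(\log\log n)$ & Theorem~\ref{thm:upper} & Theorem~\ref{thm:loglog}\\
$\sqrt2-1<\rho<1/2$ & $\Theta(n)$ & \cite{BFNS15} & Theorem~\ref{thm:linear}\\
$1/2<\rho\le1$ & $2^{\Theta(n)}$ & trivial & \cite{FMV11}\\
\bottomrule
\end{tabular}
\caption{Randomized query complexity of estimating $\OPT$.}\label{tab}
\end{table}

The three new entries follow. In all of them $0<\eps\le1/10$.

\begin{theorem}[Estimator]\label{thm:upper}
There is an $(\alpha-\eps)$-estimator that makes
$O\bigl(\eps^{-5}\log(\eps^{-1}\log(n+2))\bigr)$ queries.
\end{theorem}

\begin{theorem}[Linear lower bounds]\label{thm:linear}
For all sufficiently large $n$, depending on $\eps$:
\begin{enumerate}
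\item[(i)] every $(\alpha+\eps)$-estimator makes $\Omega(\eps^4n)$ queries;
\item[(ii)] every nonadaptive $(\alpha+\eps)$-estimator makes
$\exp(\Omega(\eps^2n))$ queries;
\item[(iii)] every algorithm that returns a set of expected value at least
$(1/4+\eps)\OPT$ makes $\Omega(\eps^6n)$ queries.
\end{enumerate}
\end{theorem}

\begin{theorem}[Doubly logarithmic lower bound]\label{thm:loglog}
For all sufficiently large $n$, depending on $\eps$, every
$(1/4+\eps)$-estimator makes more than $\frac14\log_2\ln n$ queries.
\end{theorem}

Part (iii) improves the bound of~\cite{LFKK22} and shows that double greedy
has optimal query complexity. For ratios between $1/4$ and $\alpha$,
estimation and search therefore cost $\Theta(\log\log n)$ and $\Theta(n)$
queries, respectively. The certificate of~\cite{Haj26} can be evaluated with
$n+1$ nonadaptive queries, so by part (ii) the threshold for nonadaptive
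estimation with polynomially many queries is also $\alpha$.

Theorem~\ref{thm:upper} has a dynamic consequence as well. With at most $N$
active elements, rerunning the estimator after each update costs
$O_\eps(\log\log N)$ queries in the worst case. It uses only active elements
and allows updates to depend on earlier reports. The bound in~\cite{Haj26}
is $O_\eps(\log^2N)$, expected and amortized, for oblivious updates.

We count queries and not running time; the queried sets can be large. We do
not determine the complexity at the three thresholds themselves.

\subsection{Our approach and techniques}

\paragraph{A certificate dominated by drift.}
Chain marginals are signed, so their sum over an interval of the order can
hide large terms that cancel. The \emph{drift} of an element, meaning the
amount by which its marginal falls when its context is enlarged, is
nonnegative. Its interval sums telescope, which lets~\cite{Haj26} sample an
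element in proportion to drift by binary search. This sampling cannot find
an element whose marginal is large but never changes. We therefore remove
the unchanging part of each marginal from the certificate, and pay for the
removal with the endpoint terms of the random-chain inequality. Each element
then contributes at most its drift.

\paragraph{Sampling without identifying.}
Locating the sampled element would take $\log n$ steps. We only need an
interval in which it outweighs the other elements. We implement the search
so that it follows a uniformly random branch until the drift density on that
branch falls below a random height. In a random order, this density stays
close to a deterministic decreasing profile. The first departure from the
branch can thus be located by a binary search over the $O(\log n)$ levels.
After $O(\log\log n)$ more levels, the sampled element dominates its
interval.

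\paragraph{Two lower bounds from one family.}
Give the elements hidden signs. We construct two functions that agree on
every set whose signs are nearly balanced, and whose optima have ratio
$\alpha$. One is the directed-cut example of~\cite{Haj26}. The other
reverses its curvature on the side containing its optimum. Adding small
Gaussian weights forces $\Omega(n)$ queries before an unbalanced set is
found. For the doubly logarithmic bound, we put the signs on a sparse set of
unknown size and add noise at many sizes. Each query then reveals
essentially one bit about the unknown size.

\subsection{Related work}

The modular lower bound given by a chain goes back to Edmonds~\cite{Edm70}.
Iyer, Jegelka, and Bilmes~\cite{IJB13} used it with a random order, and
Buchbinder, Feldman, and Schwartz~\cite{BFS15} analyzed a closely related
random-threshold rule. The constant $\sqrt2-1$, the endpoint terms, and the
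drift sampling that we build on are from~\cite{Haj26}.

Making two functions coincide on balanced sets is the method
of~\cite{FMV11}. The information bound in Section~\ref{sec:linear} follows
an argument of Arias-Castro, Cand\`es, and Davenport~\cite{ACD13} for
adaptive sensing. Doubly logarithmic bounds from a search over scales also
occur in group testing~\cite{FJOPS16} and adaptive sparse
recovery~\cite{IPW11,PW13}. Other work on unconstrained maximization limits
the number of rounds~\cite{CFK19,ENV18,LLV20}, or fixes the queries
deterministically in advance~\cite{CUV26,AUV26}, while allowing polynomially
many queries.

\paragraph{Organization.}
Section~\ref{sec:upper} gives the estimator. Section~\ref{sec:linear}
introduces the hard functions and proves the linear bounds.
Section~\ref{sec:loglog} proves the doubly logarithmic bound and assembles
Theorem~\ref{thm:main}.

\section{Estimation with doubly logarithmic queries}\label{sec:upper}

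\subsection{Model and preliminaries}

The ground set is $U$, the oracle returns exact real values, and $M=\OPT$.
Write $f(i\mid A)=f(A+i)-f(A)$, $t_+=\max\{t,0\}$, and $t_-=(-t)_+$. For a
vector $v$ and a set $S$, write $v(S)=\sum_{i\in S}v_i$.

The multilinear extension $F(x)$ is the expected value of a set that
contains each $i$ independently with probability $x_i$. It is concave along
nonnegative directions~\cite{CCPV11}. With $R_p$ a random set of rate $p$,
put
\[
 H(p)=F(p\1),\qquad G_\pm(p)=\sum_i\E\, f(i\mid R_p-i)_\pm .
\]
Then $H'=G_+-G_-$. By submodularity, $G_+$ is nonincreasing and $G_-$ is
nondecreasing.

\begin{lemma}[Marginal bounds]\label{lem:basic}
If $w_i$ is the marginal of $i$ with respect to all its predecessors in some
order, then $f(\varnothing)+\sum_i(w_i)_+\le M$. Moreover,
$pG_+(p)\le H(p)$ and $(1-p)G_-(p)\le H(p)$.
\end{lemma}
\begin{proof}
Insert the elements with $w_i>0$ in order; each gains at least $w_i$. This
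proves the first claim. Next, deleting from a set $R$ all elements with
$f(i\mid R-i)>0$ lowers its value by at least the sum of these marginals.
Since $f\ge0$, we get $\sum_{i\in R}f(i\mid R-i)_+\le f(R)$. Adding the
elements of negative marginal gives $\sum_{i\notin R}f(i\mid R)_-\le f(R)$
in the same way. Take expectations with $R=R_p$.
\end{proof}

\subsection{A certificate dominated by drift}

Put $a=1-1/\sqrt2$, so that $1-2a=\alpha$. We need the random-chain
inequality of~\cite{Haj26} in a form that involves only the central part of
the chain. The comparisons and the weight function in the proof are taken
from that paper.

\begin{lemma}[Central chain inequality]\label{lem:chain}
Let $f$ be submodular and $O\subseteq U$. Put $\sigma_i=1$ on $O$ and
$\sigma_i=-1$ elsewhere. Then
\[
 H(a)+H(1-a)+\int_a^{1-a}\sum_i\sigma_i\partial_iF(p\1)\,dp
 \ge2\alpha f(O)+(1-\alpha)\bigl(H(0)+H(1)\bigr).
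\]
\end{lemma}
\begin{proof}
Let $A(p)=\sum_{i\in O}\partial_iF(p\1)$ and
$B(p)=-\sum_{i\notin O}\partial_iF(p\1)$, so $H'=A-B$. Concavity gives
\begin{align*}
 (1-p)A&\ge F(\1_O+p\1_{U\setminus O})-H\ge(1-p)f(O)+pH(1)-H,\\
 pB&\ge F(p\1_O)-H\ge pf(O)+(1-p)H(0)-H.
\end{align*}
The function $k(p)=\frac12(\frac1p-\frac1{1-p})$ decreases from $1$ to $-1$
on $[a,1-a]$ and satisfies $\frac{1-k}{1-p}+\frac{1+k}p=-k'$. Hence
\begin{align*}
 A+B&=(1-k)A+(1+k)B+kH'\\
 &\ge2f(O)+(kH)'+\frac{(1-k)p}{1-p}H(1)+\frac{(1+k)(1-p)}pH(0).
\end{align*}
The last two coefficients sum to $-k'-2$ and are exchanged by
$p\mapsto1-p$. Each therefore integrates to $1-\alpha$. Integrating the
inequality proves the lemma.
\end{proof}

Set
\[
 \gamma=\eps/2,\qquad a'=\gamma+(1-2\gamma)a,\qquad
 K=\lceil1/\gamma\rceil,\qquad \omega=(1-2a')/K<\gamma/2.
\]
Give the elements independent uniform priorities in $[0,1)$, and let $P_t$
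be the set with priority below $t$. Choose $p_0$ uniformly from
$\{a'+k\omega:0\le k<K\}$, and call $W=P_{p_0+\omega}\setminus P_{p_0}$ the
\emph{slab}. For $i\in W$, let $W_{<i}$ be its predecessors in $W$, and
define
\[
 x_i=f(i\mid P_{\gamma/2}\cup W_{<i}),\quad
 y_i=f(i\mid P_{p_0}\cup W_{<i}),\quad
 z_i=f\bigl(i\mid (P_{1-\gamma/2}\setminus W)\cup W_{<i}\bigr).
\]
The contexts are nested, so $x_i\ge y_i\ge z_i$. The middle value is the
ordinary chain marginal. All three vectors telescope, so six queries give
their sums over any priority interval of the slab.

The \emph{drift} is $\mu_i=x_i-z_i$. Telescoping gives $\mu(W)\le2M$. For
$x\ge y\ge z$ define
\[
 \psi(x,y,z)=|y|-z_+-x_-,\qquad \psi_i=\psi(x_i,y_i,z_i).
\]
Checking the cases $z>0$, $x<0$, and $z\le0\le x$ shows that
$0\le\psi\le x-z$. The quantity we estimate is
\[
 \Theta=\frac{H(a')+H(1-a')}2+\frac K2\,\E\sum_{i\in W}\psi_i .
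\]

\begin{lemma}[Drift certificate]\label{lem:cert}
$\alpha(1-\eps)M\le\Theta\le M$.
\end{lemma}
\begin{proof}
Let $w$ be the chain vector of the priority order and
$Z=P_{1-a'}\setminus P_{a'}$. Then
$K\E\sum_W|y_i|=\E\sum_Z|w_i|$ and $\E w(Z)=H(1-a')-H(a')$. Therefore
$\Theta\le\E[f(P_{a'})+\sum_Z(w_i)_+]$, which is at most $M$ by
Lemma~\ref{lem:basic}.

For the lower bound, let $O$ be optimal and put $S=H(\gamma)+H(1-\gamma)$.
The map $x\mapsto F(\gamma\1+(1-2\gamma)x)$ is the multilinear extension of
a submodular function. By concavity and nonnegativity, its value at $\1_O$
is at least $(1-\gamma)^2M$. Apply Lemma~\ref{lem:chain} to it and use
$|w_i|\ge\sigma_iw_i$. This gives
\[
 H(a')+H(1-a')+K\E\sum_W|y_i|\ge2\alpha(1-\gamma)^2M+(1-\alpha)S.
\]
Given $p_0$ and the priority of $i$, the context of $x_i$ has rate at most
$\gamma$, and that of $z_i$ has rate at least $1-\gamma$. By
Lemma~\ref{lem:basic},
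\[
 K\E\sum_W\bigl((z_i)_++(x_i)_-\bigr)
 \le K\omega\bigl(G_+(1-\gamma)+G_-(\gamma)\bigr)
 \le\frac{(1-2\gamma)\alpha S}{1-\gamma}\le\alpha S.
\]
Subtract, and use $1-2\alpha>0$ and $(1-\gamma)^2\ge1-\eps$.
\end{proof}

\subsection{Sampling without identifying the element}

Fix $0<\delta<1$ and an integer $\Lambda\ge\max\{2,1/\delta,2\log_2n\}$.
Consider at most $n$ elements with independent uniform positions in $[0,1)$.
They carry triples $x_i\ge y_i\ge z_i$ that may depend on all the positions,
normalized so that $\sum_i\mu_i=1$. A \emph{request} returns the three sums
over an interval.

\begin{lemma}[Sampling by drift]\label{lem:sample}
There is a procedure that always makes $O(\delta^{-1}\log\Lambda)$ requests
and returns $Y\in[0,1]$, with the following guarantee. Suppose there are
numbers $m_i,d_i$, not depending on the positions, such that always
\begin{equation}\label{eq:hyp}
 \mu_i\le m_i,\qquad \sum_im_i\le1+\Lambda^{-3},\qquad
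 |x_i|,|y_i|,|z_i|\le d_i,\qquad\sum_id_i\le\Lambda.
\end{equation}
Then $|\E Y-\E\sum_i\psi_i|=O(\delta)$. The procedure is not given $m_i$ or
$d_i$.
\end{lemma}

We first describe a slow process that samples exactly. The procedure
imitates it while skipping most of its steps.

\begin{proof}
\emph{The exact descent.}
A dyadic interval $I$ of length $2^{-\ell}$ has level $\ell$ and density
$X(I)=2^\ell\mu(I)$. A state is a pair $(I,t)$ with $0<t<X(I)$. Start from
$([0,1),t_0)$, where $t_0$ is uniform in $(0,1)$. In each step a fair coin
picks a half $I'$ of $I$; let $I''$ be the other half. Move to $(I',t)$ if
$t<X(I')$, and otherwise to $(I'',2X(I)-t)$.

Since $X(I')+X(I'')=2X(I)$, the second move reflects the heights missing from
the lighter half onto the extra heights of the heavier half. By induction,
given the positions, the state at level $\ell$ has probability density
$2^{-\ell}$ on the set of all states of that level. Thus $I$ is visited with
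probability $\mu(I)$. The intervals shrink to the position of an element
$i^*$ with $\Pr\{i^*=i\mid\text{positions}\}=\mu_i$.

The coins alone define a uniform branch $I_0\supset I_1\supset\cdots$. Write
$X_\ell=X(I_\ell)$. If $X_1,\dots,X_\ell>t_0$, the state at level $\ell$ is
$(I_\ell,t_0)$.

\emph{The procedure.}
Put $b=\lceil6\log_2\Lambda\rceil$ and $s=\lceil b/\delta\rceil$. The
\emph{grid} consists of the levels in $\{1,\dots,\Lambda\}$ that lie in a
uniformly random residue class modulo $s$. Run binary search on the grid for
the last level with $X_\ell>t_0$, as though this test were monotone. Let
$\hat\ell$ be the largest level that passed the test, or $0$ if none did.
From $(I_{\hat\ell},t_0)$ perform $2s$ steps of the descent, reaching an
interval $I$. Return $Y=\psi(x(I),y(I),z(I))/\mu(I)$. This takes
$O(\log\Lambda+s)$ requests.

\emph{The density profile.}
Let $\lambda_i$ be $\lfloor\log_2(1/m_i)\rfloor$, truncated to
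$[0,\Lambda]$. Define
\[
 \phi_\ell=\sum_{i:\lambda_i>\ell}m_i,\qquad
 \ell^*=\min\{\ell\ge0:\phi_\ell<t_0\}\le\Lambda .
\]
At a level $\ell\le\Lambda$, call $i$ \emph{heavy} if $\lambda_i\le\ell-b$,
\emph{light} if $\lambda_i>\ell+b$, and \emph{medium} otherwise. The
elements lie in $I_\ell$ independently with probability $2^{-\ell}$. We use
four estimates.
\begin{itemize}
\item There are at most $2^{\ell-b+2}$ heavy elements, so $I_\ell$ contains
one with probability at most $4\Lambda^{-6}$.
\item The light contribution to $2^\ell m(I_\ell)$ has mean $\phi_{\ell+b}$.
Its variance is at most $2^\ell\sum_{\rm light}m_i^2\le\Lambda^{-6}$.
\item The medium contribution has mean $\phi_{\ell-b}-\phi_{\ell+b}$.
\item The nonnegative difference $2^\ell m(I_\ell)-X_\ell$ has mean at most
$\Lambda^{-3}$, by averaging over the coins for fixed positions.
\end{itemize}
The height $t_0$ is uniform and independent of the branch and the positions.
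Also, $t_0\le\phi_{\ell+b}$ holds exactly when $\ell<\ell^*-b$. Hence
\begin{align}
 \Pr\{\ell<\ell^*-b,\ X_\ell\le t_0\}&\le2\Lambda^{-3},\label{eq:early}\\
 \Pr\{\ell\ge\ell^*-b,\ X_\ell>t_0\}
 &\le\phi_{\ell-b}-\phi_{\ell+b}+2\Lambda^{-3}.\label{eq:late}
\end{align}
Let $\mathcal G$ be the event that $X_\ell>t_0$ for all $\ell<\ell^*-b$, and
that no $I_\ell$ with $\ell\le\Lambda$ contains an element heavy at level
$\ell$. By the first estimate and~\eqref{eq:early}, it fails with probability
$O(\Lambda^{-2})$.

\emph{The search is correct.}
Each element is medium at no more than $2b$ levels. Summing~\eqref{eq:late},
the expected number of levels in $[\ell^*-b,\Lambda]$ that pass the test is
$O(b)$. The grid contains one of them with probability $O(b/s)=O(\delta)$.
If it contains none and $\mathcal G$ holds, the grid levels that pass are
exactly those below $\ell^*-b$. The procedure then reproduces the exact
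descent, and $\hat\ell\ge\ell^*-b-s$.

\emph{The descent goes deep enough.}
Put $D=\lambda_{i^*}-\ell^*+2b$. On $\mathcal G$ we have $D\ge0$. This is
immediate if $\ell^*\le b$. Otherwise $i^*$ lies in $I_{\ell^*-b-1}$ and so
is not heavy at that level. On the other hand,
\[
 \E\lambda_{i^*}\le\sum_im_i\lambda_i=\sum_{\ell\ge0}\phi_\ell,\qquad
 \E\ell^*=\sum_{\ell\ge0}\min\{\phi_\ell,1\}
 \ge\sum_{\ell\ge0}\phi_\ell-\Lambda^{-2}.
\]
Since $D\ge-\Lambda$ always, it follows that $\E D_+\le2b+O(1/\Lambda)$. By
Markov's inequality, $D\le s$ except with probability $O(\delta)$. When all
these events hold, the final level satisfies
$\hat\ell+2s\ge\lambda_{i^*}+b$.

\emph{The sampled element dominates.}
Call $i$ \emph{crowded} if the other elements in its interval of level
$\lambda_i+b$ have total $d$-weight above $\delta m_i/2$. If
$\lambda_i<\Lambda$, then $2^{-\lambda_i}<2m_i$, so Markov's inequality
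bounds the probability of crowding by $4\cdot2^{-b}\Lambda/\delta\le4\Lambda^{-4}$.
Elements with $\lambda_i=\Lambda$ have total $m$-weight at most
$n2^{-\Lambda}=O(1/\Lambda)$. Elements with $\mu_i<m_i/2$ have total drift
at most $\Lambda^{-3}$.

Since $i$ is sampled with probability $\mu_i\le m_i$, we conclude the
following, except with probability $O(\delta)$: the elements of $I$ other
than $i^*$ have total $d$-weight at most $\delta\mu_{i^*}$. They change the
numerator of $Y$ by at most $3\delta\mu_{i^*}$, and they increase its
denominator by at most $2\delta\mu_{i^*}$. Thus
$|Y-\psi_{i^*}/\mu_{i^*}|\le5\delta$. Both quantities always lie in $[0,1]$,
and the second has expectation $\E\sum_i\psi_i$.
\end{proof}

\subsection{Reduction to nearly fixed marginals}

Chain marginals depend on the order, so~\eqref{eq:hyp} need not hold on the
whole slab. It does hold on most short pieces of it.

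Split the priority range of the slab into $N=2^{\lceil4\log_2\Lambda\rceil}$
equal intervals, and call the corresponding sets \emph{pools}. If
$\mu(W)=0$, put $T=0$. Otherwise choose a pool $C$ with probability
$\mu(C)/\mu(W)$, by repeated halving with $O(\log\Lambda)$ requests. Run
Lemma~\ref{lem:sample} on $C$, with the triples divided by $\mu(C)$, and put
$T=\mu(W)Y\in[0,2M]$.

\begin{lemma}[One trial]\label{lem:trial}
$|\E T-\E\sum_{i\in W}\psi_i|=O(\delta)M$.
\end{lemma}
\begin{proof}
Condition on $p_0$, the priorities outside $W$, and the pool of each element
of $W$. This fixes every $\mu(C)$, by telescoping. The positions within the
pools remain independent and uniform.

For $i\in C$, let $x_i^+$ and $x_i^-$ be the values that $x_i$ takes when $i$
is first and last in $C$, respectively. Define $z_i^\pm$ in the same way.
These numbers are fixed by the conditioning, and
$z_i^-\le z_i\le y_i\le x_i\le x_i^+$. Put
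\[
 m_i=x_i^+-z_i^-,\qquad d_i=(x_i^+)_++(z_i^-)_- .
\]
Call $C$ \emph{good} if $m(C)\le(1+\Lambda^{-3})\mu(C)$ and
$d(C)\le\Lambda\mu(C)$. A good pool of positive drift
satisfies~\eqref{eq:hyp} after normalization.

We now remove the conditioning to bound the drift in bad pools. Let
$\omega'=\omega/N$. For the pool of index $r\in\{0,\dots,N-1\}$,
\[
 \E x^+(C)=\omega'H'(\gamma/2+r\omega'),\qquad
 \E x^-(C)=\omega'H'(\gamma/2+(r+1)\omega').
\]
The same formulas hold for $z^\pm$ with $1-\gamma/2-\omega$ in place of
$\gamma/2$. We have $m_i-\mu_i\le(x_i^+-x_i^-)+(z_i^+-z_i^-)$. Sum over the
pools, and use the monotonicity of $H'$ and Lemma~\ref{lem:basic}, to obtain
\[
 \E[m(W)-\mu(W)]\le\omega'\bigl(H'(\gamma/2)-H'(1-\gamma/2)\bigr)
 \le\frac{4\omega'M}\gamma\le\frac{2M}N .
\]
Similarly, $\E d(W)\le\omega(G_+(\gamma/2)+G_-(1-\gamma/2))\le2M$. The total
drift of the bad pools is at most $\Lambda^3(m(W)-\mu(W))+d(W)/\Lambda$,
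whose expectation is at most $4M/\Lambda\le4\delta M$.

A good pool contributes bias $O(\delta)\mu(C)$ by Lemma~\ref{lem:sample}. A
bad pool contributes bias at most $\mu(C)$. Summing proves the claim.
\end{proof}

\subsection{Reporting and the choice of parameters}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $\delta=c\eps^2$ for a small absolute constant $c$, and take the least
admissible $\Lambda$. One trial computes
\[
 V=\tfrac12\bigl(f(P_{a'})+f(P_{1-a'})+KT\bigr)\in[0,(K+1)M]
\]
with $O(\eps^{-2}\log\Lambda)$ queries. By Lemma~\ref{lem:trial},
$|\E V-\Theta|\le\eps M/8$. In particular $\E V\le2M$, so the variance of $V$
is at most $2(K+1)M^2$.

By Chebyshev's inequality, the average of $O(\eps^{-3})$ independent trials
is within $\eps M/4$ of $\Theta$ with probability at least $2/3$. Report this
average divided by $1+\eps/4$. By Lemma~\ref{lem:cert}, the report is then at
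most $M$ and at least
$(\alpha(1-\eps)-\eps/4)M/(1+\eps/4)\ge(\alpha-\eps)M$.
\end{proof}

\section{Linear lower bounds}\label{sec:linear}

Notation from here on is independent of Section~\ref{sec:upper}, except for
$\alpha$. We extend an algorithm arbitrarily, with the same query budget, to
answer sequences that come from no valid instance.

\subsection{Functions that agree on balanced sets}

Fix $0<\tau\le1/100$ and $0\le\theta\le1$. Call vectors
$v,v',u,u'\in\mathbb R^U$ \emph{valid} if
\[
 |v_i'|=v_i,\quad v(U)=1,\quad|v'(U)|\le\tau,\qquad
 u\ge0,\quad u(U)\le\tau,\quad\|u'\|_1\le\tau.
\]
The first pair is the signal and the second pair is noise. Let $h(t)=t(1-t)$
and $d(S)=\operatorname{sign}(v'(S))\,(|v'(S)|-\tau)_+$. Define
\begin{gather*}
 f_0(S)=h\bigl(v(S)+u(S)\bigr)+\theta v'(S)+u'(S)+4\tau,\\
 f_+(S)=f_0(S)+d(S)^2,\qquad f_-(S)=f_0(S)-d(S)\,|d(S)|.
\end{gather*}
A set is \emph{balanced} if $|v'(S)|\le\tau$. The three functions agree on
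balanced sets.

\begin{lemma}[Hard functions]\label{lem:hard}
For valid vectors, $f_+$ and $f_-$ are nonnegative and submodular, and so is
$f_0$ when $\theta=0$. Moreover:
\begin{enumerate}
\item[(a)] $\OPT(f_+)\ge(1+\theta)/2-4\tau$;
\item[(b)] if $\theta=\alpha$, then $\OPT(f_-)\le1-1/\sqrt2+8\tau$;
\item[(c)] $f_0(S)\le1/4+8\tau$ if $S$ is balanced or $\theta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The second difference of $f_0$ in elements $i,j$ is
$-2(v_i+u_i)(v_j+u_j)\le-2v_iv_j$. Each of $d^2$ and $d|d|$ is a function of
$v'(S)$ with a $2$-Lipschitz derivative, so its second difference has
absolute value at most $2v_iv_j$. This proves submodularity.

Write $z=v(S)$. The bounds on the noise and $|v'(S)-d|\le\tau$ give
\begin{equation}\label{eq:sandwich}
 h(z)+\theta d\le f_0(S)\le h(z)+\theta d+8\tau ,
\end{equation}
which proves (c). We have $|v'(S)|\le z$ and $|v'(S)|\le\tau+1-z$. Hence
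$|d|\le\min\{z,1-z\}$, and so $h(z)\ge|d|-d^2$. Thus
$f_+\ge(1-\theta)|d|\ge0$. For $d\le0$ we have $f_-=f_+$, and for $d>0$ we
have $f_-\ge d(1+\theta-2d)\ge0$. Nonnegativity of $f_0$ for $\theta=0$ is
immediate from~\eqref{eq:sandwich}.

For (a), take $S=\{i:v_i'>0\}$. Then $|z-1/2|\le\tau/2$ and $d=z-\tau$, so
$f_+(S)\ge(1+\theta)z-\theta\tau-2\tau z\ge(1+\theta)/2-4\tau$.

For (b), the expression $\alpha d-d|d|$ is at most $\alpha^2/4$ for $d\ge0$.
On $[-1/2,0]$ it is convex, with endpoint values $0$ and
$1/4-\alpha/2=\alpha^2/4$. Finally, $1/4+\alpha^2/4=1-1/\sqrt2$.
\end{proof}

We take $\tau=\eps/20$. Since $1-1/\sqrt2=\alpha/\sqrt2$ and
$(1+\alpha)/2=1/\sqrt2$, the ratios we need are
\begin{equation}\label{eq:gaps}
 \frac{1-1/\sqrt2+8\tau}{1/\sqrt2-4\tau}<\alpha+\eps,\qquad
 \frac{1/4+8\tau}{1-4\tau}\le\frac14+\frac\eps2 .
\end{equation}

\subsection{Unbalanced sets are expensive to find}

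Let $\sigma\in\{\pm1\}^n$ be uniform and let $\xi$ be an independent standard
Gaussian vector. Take
\[
 v=\1/n,\qquad v'=\sigma/n,\qquad u=0,\qquad u'=\tau\xi/n.
\]
These vectors are valid with probability $1-o(1)$. A query to $f_0$ is
equivalent to learning $g(S)$, where $g=\theta\sigma+\tau\xi$. The Gaussian
term keeps a single exact answer from revealing many signs.

\begin{lemma}[Adaptive subset sums]\label{lem:sums}
Let $\theta\in\{\alpha,1\}$ and $q\le n$. If $S_1,\dots,S_q$ are adaptive
queries to $g$, then $\E\max_t|\sigma(S_t)|\le2\sqrt{nq}/\tau$.
\end{lemma}
\begin{proof}
Fix the algorithm's random bits. By Gram--Schmidt we may let it observe
$\langle a_t,g\rangle$ for adaptively chosen orthonormal vectors
$a_1,\dots,a_q$, with $\1_{S_t}$ in the span of the first $t$. Given $\sigma$
and the past, observation $t$ is normal with mean
$\theta\langle a_t,\sigma\rangle$ and variance $\tau^2$.

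Let $P_\sigma$ be the law of the observations, and let $\sigma^i$ be $\sigma$
with sign $i$ reversed. The chain rule for relative entropy gives
\[
 \sum_i\operatorname{KL}(P_\sigma\|P_{\sigma^i})
 =\frac{2\theta^2}{\tau^2}\,\E_{P_\sigma}\sum_{t,i}a_{t,i}^2
 =\frac{2\theta^2q}{\tau^2}.
\]
Let $\zeta\in[-1,1]^n$ be any function of the observations. Pairing $\sigma$
with $\sigma^i$ shows that
$\E\sigma_i\zeta_i\le\E_\sigma\TV(P_\sigma,P_{\sigma^i})$. Pinsker's
inequality and Cauchy--Schwarz now give
$\E\langle\sigma,\zeta\rangle\le\theta\sqrt{nq}/\tau$.

Choose $\zeta$ among the vectors $\pm\1_{S_t}$ so that
$\langle\zeta,g\rangle=\max_t|g(S_t)|$. Let $\Pi$ be the projection onto the
span of the $a_t$. Given $\sigma$, the numbers $\langle a_t,\xi\rangle$ are
independent standard Gaussians, so $\E\|\Pi\xi\|\le\sqrt q$. Also
$|\xi(S_t)|\le\sqrt n\,\|\Pi\xi\|$ for every $t$. Therefore
\[
 \theta\max_t|\sigma(S_t)|
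 \le\langle\zeta,g\rangle+\tau\sqrt n\,\|\Pi\xi\|
 \le\theta\langle\zeta,\sigma\rangle+2\tau\sqrt n\,\|\Pi\xi\|.
\]
Take expectations and use $\theta/\tau+2\tau/\theta\le2/\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Run the algorithm on $f_0$. By Lemma~\ref{lem:sums} and Markov's inequality,
one of its $q$ queries is unbalanced with probability at most
$2\tau^{-2}\sqrt{q/n}$. If none is, then the runs on $f_+$ and $f_-$ with
the same random bits coincide with this run.

For (i), take $\theta=\alpha$ and suppose $q\le\tau^4n/400$. The two runs
differ with probability at most $1/10$. With probability at least
$1/3-o(1)$, the vectors are valid and the estimator succeeds on both
functions. So for some valid vectors a single report lies between
$(\alpha+\eps)\OPT(f_+)$ and $\OPT(f_-)$. This contradicts
Lemma~\ref{lem:hard} and~\eqref{eq:gaps}.

For (ii), the queries are independent of $\sigma$. By Hoeffding's inequality,
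one of them is unbalanced with probability at most $2q\exp(-\tau^2n/2)$. The
rest of the argument is unchanged.

For (iii), take $\theta=1$ and count the output as one more query. If
$q+1\le\eps^2\tau^4n/64$, all these sets are balanced except with probability
$\eps/4$. A balanced output has ratio at most $1/4+\eps/2$ on $f_+$.
Conditional on validity, the expected ratio is thus below $1/4+\eps$ for
large $n$.
\end{proof}

\section{The doubly logarithmic lower bound}\label{sec:loglog}

We now compare $f_0$ for $\theta=0$ with $f_+$ for $\theta=1$. Their optima
are close to $1/4$ and $1$. The signal will be supported on a random set of
unknown size.

\subsection{Signal and noise at many scales}

Fix $\eps$, keep $\tau=\eps/20$, and let $n\to\infty$. Put
\[
 \Lambda=\ln n,\quad q=\lfloor\tfrac14\log_2\Lambda\rfloor,\quad
 m=\lfloor\Lambda^{2/3}\rfloor,\quad B=\lceil e^{\Lambda^{1/4}}\rceil,\quad
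 k_j=B^{3j}\ \ (1\le j\le m).
\]
Then $4^q/m=o(1)$ and $Bk_m=n^{o(1)}$. Each of $\Lambda$, $2^q$, and $q!$ is
$B^{o(1)}$.

For every $j$, draw $k_j$ independent uniform points of $U$; they form
\emph{group} $j$. Let $\kappa_j=\tau/(2mk_j\Lambda)$. Each point has its own
independent standard Gaussians $\xi,\xi'$. At its location it adds
$\kappa_j(\Lambda+\xi)$ to $u$ and $\kappa_j\xi'$ to $u'$.

Choose $J$ uniformly from $\{1,\dots,m\}$ and write $k=k_J$. Draw $Bk$
independent uniform \emph{signal points} with independent uniform signs. Each
adds $1/(Bk)$ to $v$, and its sign times $1/(Bk)$ to $v'$. With probability
$1-o(1)$ the signal points are distinct, $|v'(U)|\le\tau$, and all Gaussians
have absolute value at most $\Lambda$. The vectors are then valid.

Fix the random bits of an algorithm with exactly $q$ queries. In
\emph{experiment} $\theta\in\{0,1\}$, the answer to $S$ is the pair
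\begin{equation}\label{eq:pair}
 \bigl(v(S)+u(S),\ \theta v'(S)+u'(S)\bigr),
\end{equation}
and the algorithm is handed the value of $f_0(S)$ computed from this pair.

\subsection{A reference run with one bit per query}

We compare both experiments with a run that does not use the signal points.
For the $t$th query $S_t$, take a linear combination of
$\1_{S_1},\dots,\1_{S_{t-1}}$ that differs from $\1_{S_t}$ on as few elements
as possible, breaking ties by a fixed rule. Call $t$ \emph{near} if the
fraction of these elements is below $B/k$, and \emph{far} otherwise.

For far $t$, put $b_t=|S_t|/n$. For near $t$, let $b_t$ be the chosen linear
combination of $b_1,\dots,b_{t-1}$. The \emph{reference run} uses the pair
$(b_t+u(S_t),u'(S_t))$ in place of~\eqref{eq:pair}. It depends on $J$ only
through the $q$ bits that record which queries are near.

The queries of this run partition $U$ into at most $2^q$ nonempty
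\emph{atoms}. For an atom $A$, let $p_A=|A|/n$, and let $c_A$ count the
points of group $J$ in $A$. Call $A$ \emph{large} if $p_A\ge B/k$ and
\emph{small} if $p_A\le1/(B^2k)$.

\begin{lemma}[Atoms of the reference run]\label{lem:atoms}
With probability $1-o(1)$:
\begin{enumerate}
\item[(a)] every atom is large or small;
\item[(b)] every large atom has $c_A\ge kp_A/2$;
\item[(c)] no signal point lies in a small atom;
\item[(d)] $\sum_A\bigl[(v(A)-p_A)^2+v'(A)^2\bigr]/p_A\le1/(\sqrt B\,k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix the noise. As $J$ varies there are at most $2^q$ different runs, and so
at most $4^q$ atom sizes. The intervals $(1/(B^2k_j),B/k_j)$ are disjoint.
Hence (a) fails with probability at most $4^q/m$.

For (b), consider the partition after $t$ queries and put
\[
 \chi_t=\sum_A\frac{(c_A-kp_A)^2}{kp_A}=\sum_A\frac{c_A^2}{kp_A}-k,\qquad
 Y_t=\sum_A\frac{c_A}{kp_A}.
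\]
Condition on $J$, on all the noise except the locations of group $J$, and on
which of the first $t$ queries contain each point of that group. This
determines the next query, and leaves the points independent and uniform
within their atoms. If the next query splits $A$, its count splits
binomially. In expectation, the contribution of $A$ to $\chi$ then grows by
$c_A/(kp_A)$, and its contribution to $Y$ doubles. Since $\chi_0=0$ and
$Y_0=1$, we get $\E Y_t\le2^t$ and $\E\chi_q<2^q$. A violation of (b) forces
$\chi_q>B/4$, which has probability $o(1)$.

Given $J$, the signal is independent of the reference run. So (c) fails with
probability at most $Bk\cdot2^q/(B^2k)=o(1)$. The sum in (d) has conditional
expectation at most $2^{q+1}/(Bk)$, and Markov's inequality finishes the
proof.
\end{proof}

\subsection{Absorbing the signal in the noise}

We will show that a tiny change of the Gaussians has the same effect on the
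answers as the signal. The next lemma allows that change to depend on the
run.

\begin{lemma}[Adaptive Gaussian shift]\label{lem:shift}
Let $\Xi$ be a standard Gaussian vector. In each step $t$, let a vector $a_t$
and numbers $\beta_t,\beta_t'$ be determined by the earlier answers. Let $P$
and $P'$ be the laws of the answer sequence when the answers are
$\langle a_t,\Xi\rangle+\beta_t$ and $\langle a_t,\Xi\rangle+\beta_t'$,
respectively. Suppose that with $P$-probability at least $1-\pi$ there is a
vector $e$ with $\|e\|\le\eta$ and $\langle a_t,e\rangle=\beta'_t-\beta_t$
for all $t$. Then $\TV(P,P')\le\pi+\eta/2$.
\end{lemma}
\begin{proof}
Stop both processes just before the first step $t$ at which no such $e$
exists for steps $1,\dots,t$. This rule depends only on earlier answers.
Before stopping, if $a_t$ is in the span of its predecessors, its answer is
the same function of the past under both laws.

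For the other steps, orthonormalize the vectors to $\tilde a_t$, and apply
the same linear operations to the answers minus $\beta_t$. Given the past,
the resulting variable is $N(0,1)$ under $P$ and
$N(\langle\tilde a_t,e\rangle,1)$ under $P'$. This mean does not depend on
which solution $e$ is used. Along every stopped run, the squares of the means
sum to at most $\eta^2$. The stopped laws thus have relative entropy at most
$\eta^2/2$ and, by Pinsker's inequality, distance at most $\eta/2$. Under $P$,
stopping occurs with probability at most $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loglog}]
Suppose the reference run satisfies Lemma~\ref{lem:atoms}. We first find
small numbers $y_A$, indexed by the large atoms, such that
\begin{equation}\label{eq:system}
 \sum_{A\subseteq S_t,\ A\text{ large}}(p_A+y_A)=b_t\qquad(1\le t\le q).
\end{equation}
The small atoms have total measure at most $2^q/(B^2k)<B/k$. So for far $t$,
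the restriction of $\1_{S_t}$ to the large atoms is not a combination of the
earlier restrictions. The far equations therefore form a $0/1$ system in $y$
of full row rank, with right sides of size at most $2^q/(B^2k)$. Cramer's
rule gives a solution with at most $q$ nonzero entries, each of size at most
$q!\,2^q/(B^2k)$. For near $t$, the vector $\1_{S_t}$ equals its chosen
combination on every large atom, and $b_t$ was defined by that combination.
Its equation follows by induction.

For each large atom $A$, shift the two Gaussians of every point of group $J$
in $A$ by
\[
 \frac{v(A)-p_A-y_A}{c_A\kappa_J}\qquad\text{and}\qquad
 \frac{\theta v'(A)}{c_A\kappa_J},
\]
respectively. By (c) and~\eqref{eq:system}, this changes $u(S_t)$ by
$v(S_t)-b_t$ and $u'(S_t)$ by $\theta v'(S_t)$. These are exactly the
differences between~\eqref{eq:pair} and the reference answers. By (b) and
(d), the shift $e$ satisfies
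\[
 \|e\|^2\le\frac4{k\kappa_J^2}
 \left(\frac1{\sqrt B\,k}+\frac{q\,(q!\,2^q)^2}{B^5k}\right)
 =\frac{16m^2\Lambda^2}{\tau^2}
 \left(\frac1{\sqrt B}+\frac{q\,(q!\,2^q)^2}{B^5}\right)=o(1).
\]

Condition on $J$, all locations, and the signs. Apply Lemma~\ref{lem:shift},
treating each pair as two answers, and then average. In either experiment,
the joint law of the conditioned data and the answers is within $o(1)$ of its
law in the reference run.

By (d) and Cauchy--Schwarz, all queries of the reference run are balanced
with probability $1-o(1)$. The same then holds in experiment $1$, which
therefore coincides with the run on $f_+$ with probability $1-o(1)$.
Experiment $0$ is the run on $f_0$ with $\theta=0$. Hence the reports on these
two random instances have laws at distance $o(1)$. The bound is uniform in
the algorithm's random bits, so it also holds for randomized algorithms.

By Lemma~\ref{lem:hard}, a $(1/4+\eps)$-estimator reports at most
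$1/4+8\tau$ on $f_0$ with probability at least $2/3-o(1)$. It reports at
least $(1/4+\eps)(1-4\tau)$ on $f_+$ with probability at least $2/3-o(1)$.
These ranges are disjoint by~\eqref{eq:gaps}, a contradiction.
\end{proof}

\subsection{The four regimes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A random set of expected value at least $c\OPT$ has value at least
$\rho\OPT$ with probability at least $c-\rho$. The best of constantly many
independent copies therefore gives a $\rho$-estimator for every fixed
$\rho<c$. A uniform set has $c=1/4$~\cite{FMV11}, and double greedy has
$c=1/2$ with $O(n)$ queries~\cite{BFNS15}. Together with
Theorems~\ref{thm:upper}--\ref{thm:loglog}, this proves the first three rows.

In the last row, $2^n$ queries suffice. The lower bound is that
of~\cite{FMV11}, which in our notation reads as follows. Take $v=\1/n$,
$v'=\sigma/n$, $u=u'=0$, and $\theta=0$. The answers of $f_0$ do not depend on
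$\sigma$, so by Hoeffding's inequality it takes $\exp(\Omega(\tau^2n))$
queries to distinguish $f_0$ from $f_+$. The ratio of their optima is at most
$(1/4+8\tau)/(1/2-4\tau)$, which is below $\rho$ for small $\tau$.
\end{proof}

\end{document}
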